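\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Linear entanglement growth in arbitrary interacting lattice systems with weak noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Entanglement is expected to grow linearly in time in ergodic many-body systems, but existing derivations rely on a scrambling assumption or on solvable dynamics. In this paper, we prove linear growth for every nearest-neighbor Hamiltonian whose bonds all interact, in any dimension, once arbitrarily weak single-site noise is added. The Hamiltonian may be disordered, integrable or localized, and it is not averaged over. We show that the mean entanglement entropy of a region $A$ of any shape equals $\min_X(t|\partial X|+|A\triangle X|)$, up to constant factors that do not depend on the system size. For a ball, this means linear growth at a rate proportional to the surface area, followed by a volume law. The same law holds for all R\'enyi entropies of index $n\ge1$, after a time polylogarithmic in the diameter of the boundary. The growth rate is at least proportional to the noise strength, and this dependence cannot be improved in general. The proof compares the noisy evolution with a Haar-random circuit.
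\end{abstract}

\maketitle

\section{Introduction and results}

The growth of entanglement after a quench separates ergodic from localized matter: it is seen to be linear in the former \cite{KimHuse} and logarithmic in the latter \cite{BPM}. Ho and Abanin \cite{HoAbanin} explained the linear law with a toy model, in which each basis operator is assumed to become a random superposition of all operators in its light cone. For a ball of radius $r_A$ in $d$ dimensions they obtained $S_2(t)\propto r_A^{d-1}t$ followed by a volume law, in line with the holographic `entanglement tsunami' \cite{LiuSuh}. The scrambling assumption was not derived from a Hamiltonian.

Later works established linear growth in circuits of Haar-random gates \cite{HSZ,NRVH,NVH,vK} and in dual-unitary circuits \cite{BKP,FB}, and developed the minimal-cut picture of entanglement \cite{NRVH,JHN}. These proofs need either a completely random two-site gate or an algebraic constraint on the gate. For a given Hamiltonian with single-site noise, linear growth has been observed numerically, and the strong-noise limit has been treated perturbatively \cite{Knap,RL}. A continuum theory exists for fermion chains whose couplings are themselves noisy \cite{SN}. Rigorous results for general Hamiltonians concern the approach of a finite noisy system to a unitary design \cite{Onorati,Banchi}, or the volume law at late times \cite{Lee}. To our knowledge, no size-independent lower bound on the growth rate has been proved for a general interacting Hamiltonian, with or without noise.

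Here we give 1) such a bound, with the scrambling assumption replaced by arbitrarily weak noise, and 2) the resulting growth law for regions of every shape. We consider a rectangular box $\Lambda\subset\mathbb Z^d$ of $N\ge2$ sites, with local dimension $k\ge 2$ and Hamiltonian
\begin{align}
H(t)=\sum_x b_x(t)+\sum_e h_e(t).
\end{align}
The second sum runs over nearest-neighbor bonds. All single-site terms are placed in $b_x$, so both partial traces of $h_e$ vanish. We take $b_x$ continuous and $h_e$ continuously differentiable in time, and assume that
\begin{align}
\|b_x\|_\infty,\ \|h_e\|_\infty,\ \|\dot h_e\|_\infty\le1,\qquad \|h_e\|_2\ge J>0 .
\label{assume}
\end{align}
Here $\|\cdot\|_\infty$ is the operator norm and $\|O\|_2^2=\Tr(O^\dagger O)/\Tr\mathbb I$. The upper bounds fix the unit of time, and the lower bound says that no bond is missing. Time-independent Hamiltonians are included.

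To this we add noise of strength $0<\gamma\le1$, independently on each site, of either of two kinds. The first is a white-noise field $\sqrt\gamma\sum_{x,a}\xi_x^a(t)\lambda_x^a$, in the Stratonovich sense. The $\lambda^a$ are any fixed Hermitian operators that generate the Lie algebra $su(k)$, for example $\sigma^x$ and $\sigma^z$ for spin $1/2$. The second consists of Haar-random single-site unitary kicks, arriving at each site at Poisson rate $\gamma$. Every realization of the noise gives a unitary evolution $U(t,s)$, so a pure initial state stays pure. We write $\rho_A(t)$ for its reduced state on a region $\emptyset\ne A\ne\Lambda$ of $N_A$ sites, $S(t)$ for the von Neumann entropy, and $S_n(t)=\frac1{1-n}\log\Tr\rho_A^n(t)$. The average over the noise is $\E$. The letters $c,C$ denote positive constants that depend only on $k,d,J$ and the $\lambda^a$, and may change from line to line.

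The growth law is expressed by the cut function
\begin{align}
F_A(t)=\min_{X\subset\Lambda}\big(t\,|\partial X|+|A\triangle X|\big),
\label{cut}
\end{align}
where $\partial X$ is the set of bonds between $X$ and $\Lambda\setminus X$, and $\triangle$ is the symmetric difference. Our results are the following. First, for every initial product state,
\begin{align}
c\gamma F_A(t)\le \E S(t)\le CF_A(t)\qquad\text{for }t\ge C\gamma^{-1}\log^2(2/\gamma).
\label{R1}
\end{align}
The lower bound holds for every pure initial state, and the upper bound holds in every realization. Second, let $\ell_A$ be two plus the diameter of the set of sites touched by $\partial A$. For every pure initial state,
\begin{align}
\E\Tr\rho_A^2(t)\le2e^{-c\gamma F_A(t)}\qquad\text{for }t\ge C\gamma^{-1}\log^2(\ell_A/\gamma).
\label{R2}
\end{align}
By Markov's inequality, $S_2(t)\ge c\gamma F_A(t)/2$ except with probability $2e^{-c\gamma F_A(t)/2}$. Since $S_2/2\le S_n\le S$ for $n\ge1$, all these R\'enyi entropies obey the same law. Neither (\ref{R1}) nor (\ref{R2}) involves $N$. Third, the purity saturates at its value in a Haar-random state \cite{Lubkin}:
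\begin{align}
\Big|\E\Tr\rho_A^2(t)-\frac{k^{N_A}+k^{N-N_A}}{k^N+1}\Big|\le Ce^{-c\gamma t}\qquad\text{for }t\ge C\gamma^{-1}\log^2N .
\label{R3}
\end{align}

For a single cut in a chain, $F_A(t)=\min(t,N_A,N-N_A)$. For a ball of radius $r_A$ in the bulk, $F_A(t)$ is comparable to $r_A^{d-1}\min(t,r_A)$, which is the form proposed in Ref.~\cite{HoAbanin}. We also show that the factor $\gamma$ in the growth rate is optimal within the class (\ref{assume}). The main text gives the argument, and three technical steps are proved in the appendices.

\section{Two copies of the system give the purity}

Let $W_X$ swap two copies of the system on the sites of $X$. Then $\Tr\rho_A^2$ is the expectation value of $W_A$ in two copies of the state. In an orthonormal Hermitian basis of operators on $A$ one has $W_A=k^{-N_A}\sum_{\mathcal O}\mathcal O\otimes\mathcal O$, so this is the sum over basis operators studied in Ref.~\cite{HoAbanin}. We fix the final time $t$, let both copies see the same noise, and define
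\begin{align}
O_s=\E\big[U(t,t-s)^{\dagger\otimes2}\,W_A\,U(t,t-s)^{\otimes2}\big],\qquad 0\le s\le t.
\end{align}
For every initial state, $\E\Tr\rho_A^2(t)\le\|O_t\|_\infty$. Our task is to bound this norm.

We regard two-copy operators as vectors, with inner product $\langle u,v\rangle=k^{-2N}\Tr(u^\dagger v)$. Let $\Pi_Y$ be the orthogonal projector onto the span of $\mathbb I$ and $W_Y$ on a set of sites $Y$, acting as the identity elsewhere. Put $P_x=\Pi_{\{x\}}$, $Q_x=1-P_x$ and $P_Y=\prod_{x\in Y}P_x$. The averaged evolution, of observables or of states, has the generator
\begin{align}
\cG=\pm\cD-\gamma\cN,\qquad \cD u=i[H\otimes\mathbb I+\mathbb I\otimes H,u],\qquad \cN=\sum_x\cN_x .
\label{gen}
\end{align}
The map $\cD$ is anti-Hermitian. For kicks, $\cN_x=Q_x$. For white noise, $\cN_x=\frac12\sum_a\ad^2(\lambda_x^a\otimes\mathbb I+\mathbb I\otimes\lambda^a_x)$, whose kernel is spanned by $\mathbb I$ and $W_x$ by Schur--Weyl duality. In both cases $cQ_x\le\cN_x\le CQ_x$. In particular, the evolution never increases $\|\cdot\|_2$.

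\section{The noisy evolution contracts as much as a Haar-random circuit}

The noise alone leaves every $W_X$ unchanged, and the Hamiltonian alone preserves $\|\cdot\|_2$. Decay comes from their combination, and we measure it by
\begin{align}
\cE=\sum_e(1-\Pi_e).
\end{align}
Since $\Pi_e$ is the average over a Haar-random gate on $e$, the map $e^{-\tau\cE}$ describes a circuit that applies such gates to each bond at unit rate for a time $\tau$. This circuit is only a tool for comparison.

Our central estimate is the following. There is a number $\mu$, with $c\gamma\le\mu\le1$, such that the averaged evolution $\Psi$ of observables or states over any unit time interval satisfies
\begin{align}
\|\Psi u\|_2\le\|e^{-\mu\cE}u\|_2\qquad\text{for all }u.
\label{dom}
\end{align}
The proof is in Appendix A. The mechanism is that an interaction turns a domain wall between $\mathbb I$ and $W$ into operators that the noise can damp. Such indirect damping is known as hypocoercivity \cite{Villani,DMS}, and has been used to bound mixing times of Lindblad equations \cite{FLT,LiLu}. A spectral gap would not be enough for our purpose. We need the decay rate to be proportional to the number of broken bonds, and (\ref{dom}) provides this.

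By the spectral theorem and H\"older's inequality, (\ref{dom}) implies
\begin{align}
\|\Psi u\|_2\le\|u\|_2^{1-\mu/T}\,\|e^{-T\cE}u\|_2^{\mu/T}\qquad\text{for all }T\ge1.
\label{step}
\end{align}
Thus a vector keeps shrinking for as long as a Haar-random circuit of duration $T$ would shrink it. We next determine what this circuit does.

\section{The Haar-random circuit removes domain walls}

On each site we use a basis consisting of $\mathbb I$, $W_x$, and an orthogonal basis of the range of $Q_x$. We give the latter elements a common norm $\theta=\theta(k)$, so small that each has the form $\sum_ic_i\,a_i\otimes a_i'$ with Hermitian contractions $a_i,a_i'$ and $\sum_i|c_i|\le1$. A \emph{configuration} $\omega$ is a product of such basis elements over all sites. It satisfies $\|\omega\|_2\le\|\omega\|_\infty\le1$. Let $Y(\omega)$ be the set of sites carrying $W$, and $Z(\omega)$ the set of sites in the range of $Q$. A bond is a \emph{defect} unless it carries $\mathbb I$ on both ends or $W$ on both ends. The number of defects is $n(\omega)\ge|\partial Y(\omega)|$. We define
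\begin{align}
\|u\|_*=\max_\omega|\langle\omega,u\rangle|\le\|u\|_2 .
\end{align}

If $e$ is not a defect, $\Pi_e\omega=\omega$. If $e$ touches $Z(\omega)$, then $\Pi_e\omega=0$. For the remaining bonds we have the standard rule \cite{HSZ}
\begin{align}
\Pi_eW_Y=\frac{k}{k^2+1}\big(W_{Y\cup e}+W_{Y\setminus e}\big),\qquad \frac{2k}{k^2+1}\le\frac45 .
\end{align}
Hence $e^{-\tau\cE}\omega=\sum_{\omega'}p_\tau(\omega,\omega')\,\omega'$, where $p_\tau$ is the transition function of a killed jump process. (A similar representation is used for circuits on graphs in Ref.~\cite{SV}.) The process jumps at rate at most $\frac45n(\omega)$ and is killed at rate at least $\frac15n(\omega)$. Each jump moves one site into or out of $Y$. Since $\sum_{\omega'}p_\tau\le1$, the circuit does not increase $\|\cdot\|_*$.

We need two further properties. The first is that surviving configurations have a small cut function:
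\begin{align}
\sum_{\omega'}p_\tau(\omega,\omega')\,e^{F_{Y(\omega')}(\tau)/10}\le1 .
\label{survive}
\end{align}
To see this, consider a trajectory $\omega_s$ of the unkilled process with $M$ jumps, and put $I=\int_0^\tau n(\omega_s)\,ds$. Taking $X=Y(\omega_s)$ in (\ref{cut}) and averaging over $s$ gives $F_{Y(\omega_\tau)}(\tau)\le I+M$. The trajectory survives with probability at most $e^{-I/5}$. So the sum is at most the mean of $e^{M/10-I/10}$. The exponential martingale of the number of jumps shows that $\exp[M/10-\frac45(e^{1/10}-1)I]$ has mean at most $1$. As $\frac45(e^{1/10}-1)<\frac1{10}$, (\ref{survive}) follows.

The second property is a smoothing inequality of Nash type \cite{DSC}. There is a time $1\le\tau_0\le C\log N$ such that
\begin{align}
\|e^{-\tau_0\cE}u\|_2^2\le5\,\|u\|_2\,\|u\|_*\qquad\text{for all }u.
\label{nash}
\end{align}
It is proved in Appendix B, where we also show that $\cE\ge\frac15(1-\Pi_\Lambda)$.

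\section{Unitarity keeps the domain wall from disappearing}

It remains to exclude that the Hamiltonian carries $W_A$ to configurations which the circuit cannot damp. We claim that there is a constant $C_1\ge1$ such that, for all $\omega$ and $0\le s\le t$,
\begin{align}
|\langle\omega,O_s\rangle|\le\min\Big\{1,\ \exp\big[C_1F_{Y(\omega)}(t)-F_A(t)\log k\big]\Big\}.
\label{overlap}
\end{align}

We prove this for each realization $U=U(t,t-s)$. Consider the state $|U\rangle=k^{-N/2}\sum_iU|i\rangle_{\rm out}|i\rangle_{\rm in}$. Let $\rho_R$ be its reduced state on $R=A_{\rm out}\cup Y_{\rm in}$, and put $\Sigma(Y)=-\log\Tr\rho_R^2\ge0$. If $a,a'$ are Hermitian contractions on a set disjoint from $Y$, then
\begin{align}
\big\langle(a\otimes a')W_Y,\ U^{\dagger\otimes2}W_AU^{\otimes2}\big\rangle=\Tr(\chi_a\chi_{a'}),\qquad\chi_a=\Tr_{R^c}\big(a^T_{\rm in}|U\rangle\langle U|\big).
\end{align}
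Since $-\rho_R\le\chi_a\le\rho_R$, we have $\Tr\chi_a^2\le\Tr\rho_R^2$. By the Cauchy--Schwarz inequality and our choice of basis, the overlap with $\omega$ is at most $e^{-\Sigma(Y(\omega))}$ in modulus.

Two continuity bounds control $\Sigma$. First, $|\Sigma(Y)-\Sigma(X)|\le|Y\triangle X|\log k$. This follows from $k^{-1}\Tr\rho_R^2\le\Tr\rho_{Rx}^2\le k\Tr\rho_R^2$, valid for any added site $x$. Second,
\begin{align}
\Sigma(X)\ge|A\triangle X|\log k-Cs\,|\partial X| .
\end{align}
Indeed, equality holds at $s=0$, and increasing $s$ evolves only the input half of $|U\rangle$. Single-site terms, including the noise, are removed by passing to the interaction picture. The purity is the fourth power of the Schatten $4$-norm of the coefficient matrix of $|U\rangle$. This norm is preserved by unitaries on either side of the cut, and is not increased by a product of contractions on the two sides. Each bond of $\partial X$ is a combination of such products with coefficients of bounded sum. Hence $\Sigma(X)$ changes at rate at most $C|\partial X|$.

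Now $|A\triangle X|\ge F_A(t)-t|\partial X|$ by (\ref{cut}). The two bounds therefore give
\begin{align}
\Sigma(Y)\ge F_A(t)\log k-C_1\big(t|\partial X|+|Y\triangle X|\big).
\end{align}
Optimizing over $X$ proves (\ref{overlap}).

For $z\ge 0$ and $0<\alpha\le1$ we have $\min\{1,z\}\le z^\alpha$. We apply this to (\ref{overlap}) with $\alpha=1/(10C_1)$, and then use (\ref{survive}) with $\tau=t$. With $c_1=(\log k)/(10C_1)$, the result is
\begin{align}
\|e^{-t\cE}O_s\|_*\le e^{-c_1F_A(t)} .
\label{small}
\end{align}

\section{Universal linear growth and saturation}

We now combine these estimates, assuming first that $t\ge C\gamma^{-1}\log^2N$ with $C$ large. In particular $t\ge\max(6,\tau_0)$. We evolve the observable backward over the last $m=\lfloor t/2\rfloor\ge t/3$ units of time, and the state forward over the rest. Combining decay in $\|\cdot\|_2$ with a smoothing estimate and a light cone is a strategy known from classical spin dynamics \cite{SZ}.

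For the observable, take $T=t+\tau_0\le2t$. Equations (\ref{nash}) and (\ref{small}), with $\|O_s\|_2\le1$, give $\|e^{-T\cE}O_s\|_2^2\le5e^{-c_1F_A(t)}$ for every $s$. We iterate (\ref{step}) $m$ times, starting from $\|O_0\|_2=1$:
\begin{align}
\|O_m\|_2\le\big(5e^{-c_1F_A(t)}\big)^{\vartheta/2},\qquad\vartheta=1-(1-\mu/T)^m\ge1-e^{-\mu/6}\ge\mu/7 .
\label{obs}
\end{align}

For the state, start from any two-copy density matrix, and let $r_s$ be $k^{2N}$ times its averaged evolution to time $s$. Then $\|r_0\|_2\le k^N$, and $\|r_s\|_*\le1$ because $\|\omega\|_\infty\le1$. Equations (\ref{step}) and (\ref{nash}), with $T=\tau_0$, give
\begin{align}
\|r_{s+1}\|_2/5\le\big(\|r_s\|_2/5\big)^{1-\mu/2\tau_0}.
\end{align}
So $\|r_s\|_2\le5e<14$ once $s\ge1+(2\tau_0/\mu)\log(N\log k)$. By our assumption on $t$, this holds at $s=t-m$.

The expectation value of the Hermitian operator $O_t$ in the chosen density matrix is $\langle r_{t-m},O_m\rangle$. The Cauchy--Schwarz inequality and (\ref{obs}) thus yield
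\begin{align}
\|O_t\|_\infty\le32\,e^{-c_1\mu F_A(t)/14}.
\label{pre}
\end{align}

The same steps give saturation. The evolution commutes with $\Pi_\Lambda$ and fixes its range. Hence (\ref{dom}) and $\cE\ge\frac15(1-\Pi_\Lambda)$ give $\|O_m-\Pi_\Lambda W_A\|_2\le e^{-\mu m/5}$, and so
\begin{align}
\|O_t-\Pi_\Lambda W_A\|_\infty\le14\,e^{-\mu t/15}.
\label{sat}
\end{align}
From $\langle W_X,W_Y\rangle=k^{-|X\triangle Y|}$ one finds $\Pi_\Lambda W_A=\alpha\mathbb I+\alpha'W_\Lambda$, with $\alpha,\alpha'\ge0$ and
\begin{align}
\alpha+\alpha'=\frac{k^{N_A}+k^{N-N_A}}{k^N+1}\le\frac45 .
\end{align}
Two copies of a pure state have $W_\Lambda=1$, so this proves (\ref{R3}).

For large $C$, (\ref{sat}) also gives $\|O_t\|_\infty\le9/10$. Since $\min\{9/10,32e^{-z}\}\le e^{-z/40}$ for $z\ge0$, the prefactor in (\ref{pre}) can be dropped:
\begin{align}
\|O_t\|_\infty\le e^{-c\gamma F_A(t)}\qquad\text{for }t\ge C\gamma^{-1}\log^2N .
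\label{box}
\end{align}
This is trivially true also when $A$ is empty or the whole box. In Appendix C we apply (\ref{box}) to suitable sub-boxes, and obtain (\ref{R2}) and the lower bound in (\ref{R1}).

The upper bound in (\ref{R1}) follows from the small incremental entangling theorem \cite{SIE}. It states that a Hamiltonian term $h$ acting on $j$ sites changes the von Neumann entanglement of a pure state at rate at most $18\|h\|_\infty\,j\log k$, whatever the size of the system. Starting from a product state, the entropy of any $X$ is therefore at most $Ct|\partial X|$. The entropies of $A$ and $X$ differ by at most $|A\triangle X|\log k$, so $S(t)\le CF_A(t)$.

Let us evaluate the law for a ball of radius $r_A\ge2$, with $\Lambda$ containing the concentric ball of radius $3r_A$. The choices $X=A$ and $X=\emptyset$ give $F_A(t)\le Cr_A^{d-1}\min(t,r_A)$. Conversely, at least $cr_A^{d-1}$ lattice lines parallel to the first axis have at least $r_A$ sites inside $A$ and at least $r_A$ outside. Each such line either contains a bond of $\partial X$, or has $X$ constant along it and so contributes at least $r_A$ to $|A\triangle X|$. Therefore, for product initial states and times in the range of (\ref{R1}),
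\begin{align}
c\gamma\,r_A^{d-1}\min(t,r_A)\le\E S(t)\le C\,r_A^{d-1}\min(t,r_A).
\end{align}

Finally, the factor $\gamma$ in the rate is optimal. Take $H=\sum_{\langle xy\rangle}\sigma^z_x\sigma^z_y$ with kicks. In the interaction picture of $H$, a kick at $x$ acts only on $x$ and its neighbors. It changes $S$ by at most $C$, and only if $x$ touches $\partial A$. The remaining factor $e^{-iHt}$ is a product of commuting two-site gates, and adds at most $C|\partial A|$. Hence $\E S(t)\le C(1+\gamma t)|\partial A|$ for a product initial state. This example also shows that the results fail without noise.

\section{Conclusion}

We have proved that weak single-site noise makes the entanglement of any interacting nearest-neighbor system follow the cut function (\ref{cut}), up to constants. This gives the linear growth, the area prefactor and the volume law of the toy model of Ref.~\cite{HoAbanin} without an assumption about scrambling, and extends them to regions of any shape. In particular, localization cannot prevent linear growth once the noise is present. The quantum switch proposed in Ref.~\cite{HoAbanin} measures the purity, so (\ref{R2}) also bounds its averaged signal when both copies receive the same noise.

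Several questions remain. We have not determined the entanglement velocity, nor treated noise-free Hamiltonians. The R\'enyi bound starts only after a time of order $\log^2\ell_A$, although the von Neumann bound has no such delay. Pure dephasing noise, as simulated in Ref.~\cite{Knap}, is not covered. Some restriction on the noise is to be expected, since a conserved charge can slow the growth of $S_2$ to $\sqrt t$ \cite{RPK}.

\appendix

\section*{Appendix A: Proof of the comparison with the Haar-random circuit}

Here we prove (\ref{dom}). The assumptions (\ref{assume}) are unchanged if we reverse time or the sign of $H$. It is therefore enough to treat $\dot u=(\cD(s)-\gamma\cN)u$ for $0\le s\le1$, and to show that its propagator obeys $\|e^{\mu\cE}\Psi\|\le1$, in the norm induced by $\|\cdot\|_2$. The adjoint $\Psi^\dagger$ is a propagator of the same kind. So this also gives $\|\Psi e^{\mu\cE}\|\le1$, which is (\ref{dom}).

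We write $\cD=\sum_x\cD_x+\sum_e\cD_e$, following the terms of $H$. For a vector $w$ we put
\begin{align}
\varepsilon=\langle w,\cE w\rangle,\qquad a=\sum_x\|Q_xw\|_2^2 .
\end{align}
Since $Q_x\le1-\Pi_e$ for $x\in e$, we have $a\le2\varepsilon$.

\subsection*{I. Local estimates}

Call a map $T$ \emph{neutral} on a connected set $Y$, $|Y|\ge2$, if it acts only on $Y$ and $T\Pi_Y=\Pi_YT=0$. The maps $1-\Pi_e$ and $\cD_e$ are neutral on $e$. So are $\cD_x$ and $\cN_x$ for $x\in e$; in fact $\cD_xP_x=P_x\cD_x=0$. The commutator of two overlapping neutral maps is neutral on the union of their sets.

For connected $Y$ with $|Y|\ge2$ we have
\begin{align}
1-\Pi_Y\le3^{|Y|}\sum_{e\subset Y}(1-\Pi_e).
\label{localgap}
\end{align}
To prove this, expand a vector $w$ on $Y$ in configurations, normalized here to unit length, with coefficients $c_\omega$. The single-site Gram matrix has eigenvalues in $[\frac12,\frac32]$. Only $\mathbb I$ and $W_Y$ have no defect, so
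\begin{align}
\|(1-\Pi_Y)w\|_2^2\le(3/2)^{|Y|}\sum_{e\subset Y}\ \sum_{\omega:\,e\text{ is a defect}}|c_\omega|^2 .
\end{align}
The coefficients in the inner sum are the same for $w$ as for $(1-\Pi_e)w$. That sum is thus at most $2^{|Y|}\|(1-\Pi_e)w\|_2^2$, which proves (\ref{localgap}).

If $T$ is neutral on $Y$, then $|\langle w,Tw\rangle|\le\|T\|\,\|(1-\Pi_Y)w\|_2^2$. If in addition $P_YTP_Y=0$, we write $T=(1-P_Y)T+P_YT(1-P_Y)$ and obtain
\begin{align}
|\langle w,Tw\rangle|\le2\|T\|\,\|(1-P_Y)w\|_2\,\|(1-\Pi_Y)w\|_2 .
\end{align}
Now consider a sum of such maps $T_i$, with bounded norms, each on at most three sites, and with boundedly many touching any site. Using $1-P_Y\le\sum_{x\in Y}Q_x$, (\ref{localgap}) and the Cauchy--Schwarz inequality, we get
\begin{align}
\sum_i|\langle w,T_iw\rangle|\le C\sqrt{a\varepsilon}.
\label{offdiag}
\end{align}

\subsection*{II. The interaction exposes a domain wall to the noise}

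Let $e=\{x,y\}$. We claim that
\begin{align}
\cD_eP_e=Q_xQ_y\cD_eP_e,\qquad(\cD_eP_e)^\dagger\cD_eP_e\ge2J^2(P_e-\Pi_e).
\label{expose}
\end{align}
Write $h_e=\sum_{a,b}g_{ab}T^a_xT^b_y$, with traceless Hermitian $T^a$ orthonormal in $\|\cdot\|_2$. Put $\Delta^a=T^a\otimes\mathbb I-\mathbb I\otimes T^a$ and $\Delta=\sum_{a,b}g_{ab}\Delta^a_x\Delta^b_y$. Then $\cD_e$ annihilates $\mathbb I$ and $W_xW_y$, while
\begin{align}
\cD_eW_x=i\Delta W_x,\qquad\cD_eW_y=i\Delta W_y .
\end{align}
Both images are odd under conjugation by $W_x$, and under conjugation by $W_y$. The ranges of $P_x$ and $P_y$ are even under the respective conjugations, which gives the first claim.

On one site, $\langle\Delta^a,\Delta^b\rangle=2\delta_{ab}$ and $\Tr(\Delta^a\Delta^bW)=0$. So the two images are orthogonal, and each has norm $2\|h_e\|_2\ge2J$. Any $u$ in the range of $P_e$ on this bond is $\alpha W_x+\alpha'W_y$ plus a vector in the range of $\Pi_e$. Hence
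\begin{align}
\|\cD_eu\|_2^2\ge4J^2(|\alpha|^2+|\alpha'|^2)\ge2J^2\|(1-\Pi_e)u\|_2^2,
\end{align}
which is the second claim.

Following the usual construction of a hypocoercive corrector \cite{DMS}, we define the Hermitian map
\begin{align}
\cM=\sum_e\cM_e,\qquad\cM_e=P_e\cD_e-\cD_eP_e .
\end{align}
Each $\cM_e$ is neutral. By (\ref{expose}), $P_e\cD_eP_e=0$. For overlapping bonds $e,e'$ with union $Y$, this gives
\begin{align}
P_Y[\cM_e,\cD_{e'}]P_Y=-(\cD_eP_Y)^\dagger\cD_{e'}P_Y-(\cD_{e'}P_Y)^\dagger\cD_eP_Y .
\end{align}
If $e\ne e'$, pick $x\in e\setminus e'$. The range of $\cD_eP_Y$ lies in that of $Q_x$, and the range of $\cD_{e'}P_Y$ lies in that of $P_x$, so the right side vanishes. If $e=e'$, it is at most $-4J^2(P_e-\Pi_e)$. Also $P_e[\cM_e,\cD_x]P_e=0$.

After subtracting the blocks with $e=e'$, we may apply (\ref{offdiag}) to all that remains of $[\cM,\cD]$. Since $\sum_e\langle w,(P_e-\Pi_e)w\rangle\ge\varepsilon-2da$ and $a\le\sqrt{2a\varepsilon}$, we find
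\begin{align}
\langle w,[\cM,\cD]w\rangle\le-4J^2\varepsilon+C\sqrt{a\varepsilon}.
\label{comm}
\end{align}
The bound (\ref{offdiag}) also applies to $\cM$, to $\dot\cM$ and to $[\cE,\cD]$. For the last of these we use that $\Pi_e$ commutes with every $P_x$.

\subsection*{III. A time-dependent weight}

We now put the corrector in an exponent, with time-dependent coefficients in the spirit of Ref.~\cite{Herau}. Let
\begin{align}
w(s)=e^{\cB(s)}u(s),\qquad\cB=\eta(s)\cM+\nu(s)\cE,
\end{align}
where $\eta\ge0$, and $|\eta|,|\dot\eta|,|\nu|,|\dot\nu|\le\delta\gamma$ for a small $\delta$. With $\cG=\cD-\gamma\cN$,
\begin{align}
\dot w=\big(\cG+[\cB,\cG]+\dot\cB+\mathcal R\big)w,\qquad\mathcal R=\sum_{n\ge2}\frac{\ad_\cB^n\cG}{n!}+\sum_{n\ge1}\frac{\ad_\cB^n\dot\cB}{(n+1)!}.
\end{align}

We group the terms of $\cG$, $\cB$ and $\dot\cB$ by bonds. Those of $\cG$ have norm at most $C$, and the others at most $C\delta\gamma$. Applied to the term on one bond, $\ad_\cB^n$ produces at most $(2d)^n(n+1)!$ nonzero nested commutators. Each is neutral on a connected set of at most $n+2$ sites containing that bond. We bound each by (\ref{localgap}) and sum over the starting bond. Any given bond is then counted for at most $C(n+2)^d$ starting bonds. Hence there is a constant $\delta_0$ such that, for $\delta\le\delta_0$,
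\begin{align}
|\langle w,\mathcal Rw\rangle|\le\sum_{n\ge2}(C\delta\gamma)^n\varepsilon\le C'\delta^2\gamma^2\varepsilon .
\end{align}

The maps $\cD$ and $[\cB,\cN]$ are anti-Hermitian, and do not change $\|w\|_2$. We have $\langle w,\cN w\rangle\ge ca$ and $\dot\cB=\dot\eta\cM+\eta\dot\cM+\dot\nu\cE$. Using (\ref{offdiag}) and (\ref{comm}),
\begin{align}
\mathrm{Re}\langle w,\dot w\rangle&\le-c\gamma a+C\delta\gamma\sqrt{a\varepsilon}+\big(\dot\nu-4J^2\eta+C'\delta^2\gamma^2\big)\varepsilon\nonumber\\
&\le\big(\dot\nu-4J^2\eta+C_*\delta^2\gamma\big)\varepsilon .
\label{diss}
\end{align}
In the last step we maximized over $a$. The constant $C_*$ does not depend on $\delta$, $\gamma$ or $N$, and we take $C_*\ge\max(1,1/\delta_0)$.

Finally, we choose
\begin{align}
\delta=\frac{J^2}{3C_*},\qquad\eta(s)=\delta\gamma\,s(1-s),\qquad\nu(s)=\int_0^s\big(4J^2\eta(s')-C_*\delta^2\gamma\big)\,ds' .
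\end{align}
Since $J\le1$, the required bounds on $\eta$, $\nu$ and their derivatives hold. The right side of (\ref{diss}) vanishes, so $\|w(1)\|_2\le\|w(0)\|_2$. Moreover $\cB(0)=0$ and $\cB(1)=\mu\cE$, with $\mu=\nu(1)=J^4\gamma/(9C_*)$. This proves $\|e^{\mu\cE}\Psi\|\le1$.

\section*{Appendix B: Proof of the smoothing inequality}

Here we prove (\ref{nash}). Choose a nearest-neighbor path that snakes through the box and visits every site once. Let $\cE'\le\cE$ be the sum of $1-\Pi_e$ over the bonds of the path. Let $V_m$ be the span of the configurations with at most $m$ defects on the path.

\subsection*{I. Vectors orthogonal to $V_m$ decay quickly}

In the jump process of $\cE'$, a jump removes one defect of the path and creates at most one. So $\cE'$ preserves $V_m$. On the quotient by $V_m$, every configuration is killed at rate at least $(m+1)/5$. There $e^{-\tau\cE'}$ has norm at most $e^{-(m+1)\tau/5}$, in the $\ell^1$ norm of the coefficients. As $\cE'$ is Hermitian, its eigenvalues on $V_m^\perp$ are those on the quotient, and hence are at least $(m+1)/5$. If $u_m$ denotes the orthogonal projection of $u$ onto $V_m$, we obtain
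\begin{align}
\langle u,\cE u\rangle\ge\frac{m+1}{5}\big(\|u\|_2^2-\|u_m\|_2^2\big).
\label{fk}
\end{align}
For $m=0$, this is the bound $\cE\ge\frac15(1-\Pi_\Lambda)$ quoted in the main text.

\subsection*{II. Vectors in $V_m$ have short expansions}

We show that there is a constant $C_0\ge1$ such that every $v=\sum_\omega c_\omega\omega$ in $V_m$ satisfies
\begin{align}
\sum_\omega|c_\omega|\le2N^{C_0m}\|v\|_2 .
\label{l1}
\end{align}
For $m=0$ this follows from $\langle\mathbb I,W_\Lambda\rangle\le1/2$. For $m\ge1$ put $r=m+1$. The defects cut the path into at most $r$ segments, each carrying a single basis element, so at most $N^mk^{4r}$ configurations occur. It therefore suffices to show that $|c_\omega|\le(4N/\theta)^r\|v\|_2$.

Components of $v$ with different sets $Z$, or different basis elements on $Z$, are orthogonal. Fix one component, and note that $|Z|\le r$. Its factor on the other sites is a combination $f$ of swaps $W_Y$, with $\|f\|_2\le\theta^{-r}\|v\|_2$. Label those sites $x_1,x_2,\dots$ in the order of the path, and introduce the cumulative parities $\sigma_i=W_{x_1}\cdots W_{x_i}$. (These variables are also used in Ref.~\cite{Thabet}.) The swaps $W_Y$ correspond one-to-one to the monomials $\sigma_I=\prod_{i\in I}\sigma_i$. At most $r$ segments means $|I|\le r$, so $f=\sum_{|I|\le r}f_I\sigma_I$.

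Under the normalized trace, the $W_x$ are independent signs whose two probabilities have ratio $(k+1)/(k-1)\le3$. Flipping one $\sigma_i$ changes at most two of these signs, and so changes a probability by a factor of at most $9$. The discrete derivative $\partial_if=\frac12\sigma_i(f-f\circ\mathrm{flip}_i)$ therefore obeys $\|\partial_if\|_2\le2\|f\|_2$. With $\partial_I=\prod_{i\in I}\partial_i$ we have
\begin{align}
f_I=\partial_If-\sum_{I'\supsetneq I}f_{I'}\,\sigma_{I'\setminus I}.
\end{align}
Thus the numbers $\alpha_j=\max_{|I|=j}|f_I|$ satisfy $\alpha_j\le2^r\|f\|_2+\sum_{i=1}^{r-j}N^i\alpha_{j+i}$. Downward induction from $j=r$ gives $\alpha_j\le2^r(2N)^{r-j}\|f\|_2$. This is the required bound on the coefficients, and (\ref{l1}) follows.

\subsection*{III. Completing the proof}

Put $\beta=N^{2C_0}$. By (\ref{l1}) and duality, $\|u_m\|_2^2\le4\beta^m\|u\|_*^2$. Since $e^{-\tau\cE}$ does not increase $\|\cdot\|_*$, (\ref{fk}) shows that $y(\tau)=\|e^{-\tau\cE}u\|_2^2$ obeys
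\begin{align}
\frac{dy}{d\tau}\le-\frac{2(m+1)}{5}\big(y-4\beta^m\|u\|_*^2\big).
\end{align}
At $\tau_0=\frac52\log\beta$ we get $y\le\beta^{-m-1}\|u\|_2^2+4\beta^m\|u\|_*^2$, for every $m\ge0$. For $u\ne0$, choose $m$ with $\beta^m\le\|u\|_2/\|u\|_*<\beta^{m+1}$. This gives (\ref{nash}).

\section*{Appendix C: Removing the dependence on the system size}

Here we deduce (\ref{R2}) and the lower bound in (\ref{R1}) from (\ref{box}). Let $\Gamma$ be a set of bonds, and let $U_0$ be the evolution with these bonds deleted, under the same noise. Then $U(t,0)=VU_0(t,0)$, where $V$ is generated over $0\le s\le t$ by the Hamiltonian
\begin{align}
\sum_{e\in\Gamma}\hat h_e(s),\qquad\hat h_e(s)=U_0(t,s)\,h_e(s)\,U_0(t,s)^\dagger .
\end{align}
We use the Lieb--Robinson bound \cite{LR} in the following form. There is a velocity $v=v(d)$ such that
\begin{align}
\hat h_e(s)=\sum_{r\ge1}\hat h_e^{(r)}(s),\qquad\|\hat h^{(r)}_e(s)\|_\infty\le C\min\{1,e^{vt-r}\},
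\label{lr}
\end{align}
where $\hat h_e^{(r)}$ is Hermitian and supported within distance $r$ of $e$. This holds in every realization, because single-site terms can be removed in the interaction picture. If no bond of $\partial A$ lies within distance $r$ of $e$, then $\hat h_e^{(r)}$ acts entirely inside or entirely outside $A$.

\subsection*{I. The purity}

Let $L=\lceil(v+3)t|\partial A|\rceil$. Take the smallest box containing $\partial A$, enlarge it by $L$ in all directions, and intersect it with $\Lambda$. Call the result $\Lambda'$, and let $\Gamma$ be the set of bonds leaving it. Since $|\partial A|\le d\ell_A^d$, we have $\log|\Lambda'|\le C\log(t\ell_A)$. With a large constant, the condition on $t$ in (\ref{R2}) therefore implies the condition in (\ref{box}) for $\Lambda'$, and also $|\Lambda'|\le e^t$.

The terms with $r<L$ in (\ref{lr}) generate a unitary $V_0$ that factorizes between $A$ and its complement. The other terms give
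\begin{align}
\|V-V_0\|_\infty\le Ct|\Lambda'|e^{vt-L}\le\tfrac14e^{-t|\partial A|}\le\tfrac14e^{-F_A(t)} .
\end{align}
Thus the purities under $U$ and $U_0$ differ by at most $e^{-F_A(t)}$.

No bond of $\partial A$ lies outside $\Lambda'$, so the part of $U_0^{\otimes2}$ acting there commutes with $W_A$. By (\ref{box}), the mean purity under $U_0$ is at most $e^{-c\gamma F'}$, where $F'$ is the cut function of $A\cap\Lambda'$ in the box $\Lambda'$.

It remains to check that $F'\ge F_A(t)$. A minimizer $X'$ for $F'$ differs from $A\cap\Lambda'$ on at most $t|\partial A|<L$ sites. It therefore agrees with $A$ on one of the $L$ shells added in the enlargement. Keep $X'$ inside that shell, and replace it by $A$ outside. This creates no new boundary bond and no new disagreement with $A$. So $F_A(t)\le F'$, which proves (\ref{R2}).

\subsection*{II. The von Neumann entropy}

Divide $\Lambda$ into boxes $\Lambda_j$ by a cubic grid of spacing $\ell=\lceil t^{2d+4}\rceil$, with a uniformly random offset. Let $\Gamma$ be the set of bonds between different boxes. Each bond belongs to $\Gamma$ with probability $1/\ell$. With a large constant, the condition on $t$ in (\ref{R1}) implies the condition in (\ref{box}) for every $\Lambda_j$.

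Let $F_j$ be the cut function of $A\cap\Lambda_j$ in $\Lambda_j$, and let $S^0$ be the entropy of $A$ under $U_0$. The boxes evolve with independent noise, so the averaged swap operator is a tensor product over them. The mean purity under $U_0$ is thus at most $\prod_je^{-c\gamma F_j}$. By $S\ge S_2$ and Jensen's inequality,
\begin{align}
\E S^0\ge c\gamma\sum_jF_j .
\label{patch}
\end{align}

Next we restore the deleted bonds. By the small incremental entangling theorem, $\hat h_e^{(r)}$ changes the entropy at rate at most $Cr^d\|\hat h_e^{(r)}\|_\infty$. It has no effect unless $e$ is within distance $r$ of $\partial A$, which holds for at most $Cr^d|\partial A|$ bonds. Denoting the average over the offset by a bar, we find
\begin{align}
\overline{|S-S^0|}\le\frac{Ct|\partial A|}{\ell}\sum_{r\ge1}r^{2d}\min\{1,e^{vt-r}\}\le\frac{C|\partial A|}{t^2}.
\label{restore}
\end{align}

Finally, we compare $\sum_jF_j$ with $F_A(t)$. Let $X$ be the union of minimizers $X_j$ for the $F_j$. For $i=1,\dots,\lfloor t\rfloor$, let $X^{(i)}$ agree with $A$ on the sites at distance less than $i$ from the endpoints of $\Gamma$, and with $X$ elsewhere. Every bond of $\partial X^{(i)}$ is of one of three types:
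\begin{enumerate}
\item a boundary bond of some $X_j$ inside $\Lambda_j$;
\item a bond of $\partial A$ within distance $t$ of $\Gamma$;
\item a bond touching a site of $X\triangle A$ at distance exactly $i$ from the endpoints of $\Gamma$.
\end{enumerate}
Let $n_\Gamma$ count the second type, so that $\overline{n_\Gamma}\le Ct|\partial A|/\ell$. Averaged over $i$, the third type contains at most $2d|X\triangle A|/\lfloor t\rfloor$ bonds. Also $|X^{(i)}\triangle A|\le|X\triangle A|$. Using $X^{(i)}$ in (\ref{cut}) and averaging over $i$ gives
\begin{align}
F_A(t)\le(4d+1)\sum_jF_j+t\,n_\Gamma .
\end{align}
Together with (\ref{patch}) and (\ref{restore}), averaged over the offset, this yields
\begin{align}
\E S(t)\ge c\gamma F_A(t)-C|\partial A|/t^2 .
\end{align}
For every $X$ we have $|\partial A|\le|\partial X|+2d|A\triangle X|$, so $|\partial A|\le2dF_A(t)$ when $t\ge1$. In the range of times in (\ref{R1}), the second term is therefore at most half of the first. This proves the lower bound in (\ref{R1}).

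\end{document}
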